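\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hh}{\operatorname{h}}
\allowdisplaybreaks

\title{Non-Quadraticity of the Erd\H{o}s--Borwein and Reciprocal Fibonacci Constants by Taylor Expansion on a Geometric Grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We expand the two-variable $q$-logarithm along a geometric grid and estimate the determinant of its Taylor coefficients. It follows that the Erd\H{o}s--Borwein constant $\sum 1/(2^n-1)$ is not a quadratic irrational, and neither is any other series $\sum 1/(t^n+r)$ with integral $t$ and rational $r\ne0$. The same holds for the sum of the reciprocal Fibonacci numbers, even over $\Q(\sqrt5)$. We also enlarge the set of rational bases for which Chowla's irrationality conjecture is known.
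\end{abstract}

\noindent{\it 2020 Mathematics Subject Classification:} 11J72; 11B39; 30E05; 33D15

\section{Introduction}

In 1948, Erd\H{o}s \cite{Erd} proved the irrationality of the Lambert series $\sum_{n\ge1}1/(t^n-1)$ for integers $t\ge2$. P.~Borwein \cite{Bor} extended this to the $q$-logarithms $\sum_{n\ge1}1/(t^n+r)$ with rational $r\neq0$, which answered a question of Erd\H{o}s on the case $t=2$, $r=-3$. Andr\'e-Jeannin \cite{AJ} showed that the sum of the reciprocals of the Fibonacci numbers $F_n$ is irrational, and Bundschuh and V\"a\"an\"anen \cite{BV} showed that it does not lie in $\Q(\sqrt5)$. Sharper measures of irrationality followed, see Zudilin \cite{Z04} and, for recent work on such series, Koizumi and Yokoi \cite{KY}. The two constants
\begin{gather*}
E=\sum_{n=1}^\infty\frac1{2^n-1}=1.60669\dots,\qquad
\psi=\sum_{n=1}^\infty\frac1{F_n}=3.35988\dots
\end{gather*}
are expected to be transcendental. They are not values of modular forms, so Nesterenko's theorem \cite{Nes} does not apply to them. As far as we know, it has remained open even whether they are roots of quadratic equations with integer coefficients.

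In this paper we show that they are not. More generally, if $t$ is an integer with $|t|\ge2$, a Pisot number or a Salem number, then none of the series $\sum_{n\ge1}1/(t^n+r)$ with $0\ne r\in\Q(t)$ lies in a quadratic extension of $\Q(t)$ (Corollary~\ref{cor:main}). This is deduced from a lower bound for the degree of an algebraic value of the $q$-logarithm (Theorem~\ref{thm:main}). The bound does not reach degree three, and we make no claim about transcendence.

The same bound applies to Chowla's conjecture \cite{Cho,Erd} that $\sum_{n\ge1}1/(t^n-1)$ is irrational for every rational $t=a/b>1$. The results of \cite{BV} confirm the conjecture when $\log b/\log a<\frac12-\frac1{\pi^2}=0.398\dots$, and the linear forms of \cite{Z04} allow this to be raised to about $0.405$. We obtain the range $\log b/\log a<0.5705$, which contains $5/2$, $7/3$ and every $a/b$ with $a>b^2$. It does not contain $3/2$.

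Our argument resembles the method of Schlosser and Yoo \cite{SY}, who build on work of Ismail \cite{Is} and Cooper \cite{Coo}. They compute the Taylor coefficients of a function along a geometric progression in two ways, once from the action of a divided difference operator on a basis and once as explicit sums of values of the function. In several variables the progression becomes a product grid \cite[Theorems~2.10--2.12]{SY}. For the theta functions considered there, the comparison produces summation formulas. We make a similar comparison, with the simplest divided difference operator, for a function whose values on the grid are all linear in the constant under study. The first computation shows that the determinant of the Taylor coefficients is small and nonzero. The second shows that it is a polynomial in that constant. Further Taylor expansions, at $q=\infty$ and at roots of unity, control the height of this polynomial.

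Determinants have been used for $q$-series before. B\'ezivin \cite{Bez} introduced Hankel determinants for the Tschakaloff function. Krattenthaler, Rochev, V\"a\"an\"anen and Zudilin \cite{KRVZ} extracted powers of $q$ and cyclotomic factors from such determinants and proved the non-quadraticity of the values of the $q$-exponential function. Our overall plan follows theirs. Closest to our subject is Zudilin's paper \cite{Z16}, where Hankel determinants of Pad\'e approximations give the irrationality of the two-variable $q$-logarithm. For recent uses of large determinants in the study of zeta values, see \cite{FLSZ}. What is particular to the determinant below is that its rows move one variable and its columns move the other.

The rest of this section fixes notation and recalls what we need about $q$-logarithms, Taylor expansions and heights. The new results are in Sections~\ref{sec:det} and~\ref{sec:roots}.

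\subsection{The two-variable $q$-logarithm}

We write $(a;q)_n=\prod_{k=0}^{n-1}(1-aq^k)$. For $0<|q|<1$, $|z|<1$ and $x\notin\{1,q^{-1},q^{-2},\dots\}$, let
\begin{gather*}
F(x,z)=\sum_{k=0}^\infty\frac{z^k}{1-xq^k}.
\end{gather*}
If also $|x|<1$, then
\begin{gather}\label{double}
F(x,z)=\sum_{k,n\ge0}q^{kn}x^nz^k=F(z,x).
\end{gather}
The definition gives the two functional equations
\begin{gather}\label{feq}
F(x,z)=\frac1{1-x}+zF(qx,z),\qquad F(x,z)=\frac1{1-z}+xF(x,qz).
\end{gather}
The series mentioned above belong to the case $z=q$. Indeed, for $q=1/t$,
\begin{gather}\label{spec}
\sum_{n=1}^\infty\frac1{t^n+r}=qF(-rq,q),\qquad\sum_{n=1}^\infty\frac1{t^n-1}=qF(q,q).
\end{gather}

\subsection{Taylor expansion by divided differences}

Let $R$ be a commutative ring and let $y_1,\dots,y_m$ be units of $R$. For a unit $a$, the operator
\begin{gather*}
\partial_ag(y)=\frac{g(y)-g(a)}{y-a}
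\end{gather*}
maps $R[y,y^{-1}]$ to itself. The \emph{Taylor coefficients} of $g\in R[y,y^{-1}]$ are
\begin{gather*}
g^{[k]}=(\partial_{y_k}\cdots\partial_{y_1}g)(y_{k+1})\in R,\qquad 0\le k<m.
\end{gather*}
Iteration of $g(y)=g(a)+(y-a)\partial_ag(y)$ gives Newton's formula
\begin{gather}\label{taylor}
g(y_i)=\sum_{k=0}^{i-1}g^{[k]}\,(y_i-y_1)\cdots(y_i-y_k).
\end{gather}
When the differences of the nodes are invertible, it is inverted by
\begin{gather}\label{cooper}
g^{[k]}=\sum_{i=1}^{k+1}g(y_i)\prod_{\substack{1\le l\le k+1\\ l\ne i}}\frac1{y_i-y_l}.
\end{gather}
For nodes in geometric progression, \eqref{taylor} and \eqref{cooper} are limiting cases of the Taylor theorem and of the formula for the iterated operator in \cite[Theorems~2.2 and~2.4]{SY}. Put $V(y_1,\dots,y_m)=\prod_{i<l}(y_l-y_i)$.

\begin{Lemma}\label{lem:taylor}
Let $M$ be an $N\times N$ matrix over $R$. Suppose that $m$ of its rows are $(g_1(y_i),\dots,g_N(y_i))$, $1\le i\le m$, with $g_j\in R[y,y^{-1}]$. Let $M'$ be obtained by replacing these rows by $(g_1^{[i-1]},\dots,g_N^{[i-1]})$. Then
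\begin{gather*}
\det M=V(y_1,\dots,y_m)\det M'.
\end{gather*}
The same holds over $R((x))$ if the $g_j$ are formal Laurent series in $x$ with coefficients in $R[y,y^{-1}]$.
\end{Lemma}

\begin{proof}
By \eqref{taylor}, applied coefficientwise in the second case, the old rows arise from the new ones by a triangular matrix with diagonal entries $(y_i-y_1)\cdots(y_i-y_{i-1})$.
\end{proof}

For monomials, the determinant of the Taylor coefficients is a Schur polynomial. If $0\le n_1<\dots<n_N$ and $\lambda$ is the partition with parts $n_j-j+1$, then
\begin{gather}\label{schur}
\det\big(y_i^{n_j}\big)_{1\le i,j\le N}=V(y_1,\dots,y_N)\,s_\lambda(y_1,\dots,y_N).
\end{gather}
We shall use that $s_\lambda$ has nonnegative coefficients, Cauchy's identity $\sum_\lambda s_\lambda(u)s_\lambda(v)=\prod_{i,j}(1-u_iv_j)^{-1}$, and Cauchy's determinant
\begin{gather}\label{cauchy}
\det\left(\frac1{u_i-v_j}\right)=\pm\frac{V(u)V(v)}{\prod_{i,j}(u_i-v_j)}.
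\end{gather}
See \cite[Chapter~I]{Mac} for these facts.

\subsection{Heights and cyclotomic polynomials}

Let $\hh(\gamma)$ be the absolute logarithmic Weil height of an algebraic number $\gamma$. For a polynomial $P$, let $\|P\|$ be the sum of the absolute values of its coefficients. The product formula implies Liouville's inequality, see \cite[Proposition~3.14]{Wal}.

\begin{Theorem}\label{thm:liouville}
Let $\gamma_1,\dots,\gamma_m\in\mathbb C$ lie in a number field of degree $D$, and let $P\in\Z[X_1,\dots,X_m]$ satisfy $P(\gamma_1,\dots,\gamma_m)\neq0$. Then
\begin{gather*}
\log|P(\gamma_1,\dots,\gamma_m)|\ge-D\Big(\log\|P\|+\sum_{i=1}^m\hh(\gamma_i)\deg_{X_i}P\Big).
\end{gather*}
\end{Theorem}

We denote by $\Phi_d(q)$ the $d$-th cyclotomic polynomial, by $\varphi(d)$ its degree, and by $\tau(d)$ the number of divisors of $d$. Write $u_+=\max(u,0)$. From $\sum_{d\mid n}\varphi(d)=n$ and $\sum_{d\le u}\varphi(d)=3u^2/\pi^2+O(u\log u)$ one gets
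\begin{gather}\label{phisums}
\sum_{d\ge1}\varphi(d)\Big\lfloor\frac md\Big\rfloor=\frac{m(m+1)}2,\qquad
\sum_{d\ge1}\varphi(d)(u-d)_+=\frac{u^3}{\pi^2}+O(u^2\log u).
\end{gather}
Since $|\Phi_d(q)|=\prod_{m\mid d}|1-q^m|^{\mu(d/m)}$, we also have
\begin{gather}\label{phibound}
\big|\log|\Phi_d(q)|\big|\le\tau(d)\log\frac2{1-|q|},\qquad|q|<1.
\end{gather}

\section{Taylor determinants on a geometric grid}\label{sec:det}

Let $q$, $x$, $z$, $X$ be indeterminates. For $i,j\ge0$ define
\begin{gather}\label{fij}
f_{ij}=x^{-j}z^{-i}q^{-ij}\left(X-\sum_{k=0}^{i-1}\frac{z^k}{1-xq^k}-\sum_{n=0}^{j-1}\frac{x^n}{1-zq^n}+\sum_{k=0}^{i-1}\sum_{n=0}^{j-1}q^{kn}x^nz^k\right).
\end{gather}
These are the values which \eqref{feq} forces on the grid $(xq^i,zq^j)$ if the value at $(x,z)$ is $X$.

\begin{Lemma}\label{lem:grid}
The array $f_{ij}$ satisfies
\begin{gather}\label{rec}
f_{ij}=\frac1{1-xq^i}+zq^jf_{i+1,j},\qquad f_{ij}=\frac1{1-zq^j}+xq^if_{i,j+1}.
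\end{gather}
If $u_{ij}$ is another solution of \eqref{rec} for $i\ge0$, $j\ge j_0$, then
\begin{gather}\label{unique}
f_{ij}=u_{ij}+Yx^{-j}z^{-i}q^{-ij}
\end{gather}
in that range, with $Y$ independent of $i$ and $j$.
\end{Lemma}

\begin{proof}
Let $T_{ij}$ be the expression in parentheses in \eqref{fij}. Then
\begin{gather*}
T_{ij}-T_{i+1,j}=\frac{z^i}{1-xq^i}-z^i\sum_{n=0}^{j-1}(xq^i)^n=\frac{x^jz^iq^{ij}}{1-xq^i},
\end{gather*}
which is the first relation. The second follows by symmetry. The difference of two solutions, multiplied by $x^jz^iq^{ij}$, is invariant under $i\mapsto i+1$ and under $j\mapsto j+1$.
\end{proof}

The object of our study is
\begin{gather*}
\Delta_N=\det(f_{ij})_{1\le i,j\le N}.
\end{gather*}
For $X=F(x,z)$ we have $f_{ij}=F(xq^i,zq^j)$. By the row and column operations of Lemma~\ref{lem:taylor}, $\Delta_N$ is then the determinant of the two-variable Taylor coefficients of $F$ on the grid, multiplied by two Vandermonde products. We first evaluate it from the power series \eqref{double}. Let $\delta=(N-1,\dots,1,0)$, write $q^\nu=(q^{\nu_1},\dots,q^{\nu_N})$, and put
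\begin{gather}\label{VN}
V_N=V\big(1,q,\dots,q^{N-1}\big)=\pm q^{\binom N3}\prod_{l=1}^{N-1}(q;q)_l.
\end{gather}

\begin{Theorem}\label{thm:expansion}
Let $q$, $x$, $z$ be nonzero complex numbers of modulus less than $1$, and let $X=F(x,z)$. Then
\begin{gather}\label{expansion}
\Delta_N=\big(xzq^2\big)^{\binom N2}V_N^3\sum_{\lambda,\mu}(xq)^{|\lambda|}(zq)^{|\mu|}\,s_\lambda\big(q^\delta\big)^2s_\mu\big(q^\delta\big)s_\mu\big(q^{\lambda+\delta}\big),
\end{gather}
where $\lambda$ and $\mu$ run over the partitions with at most $N$ parts.
\end{Theorem}

\begin{proof}
By \eqref{double}, $f_{ij}=\sum_{n,k}(xq^i)^nq^{nk}(zq^j)^k$, and this series converges absolutely. Two applications of the Cauchy--Binet formula give
\begin{gather*}
\Delta_N=\sum_{\substack{0\le n_1<\dots<n_N\\0\le k_1<\dots<k_N}}
\det\big((xq^i)^{n_a}\big)\det\big(q^{n_ak_b}\big)\det\big((zq^j)^{k_b}\big).
\end{gather*}
Let $\lambda$ and $\mu$ correspond to $(n_a)$ and $(k_b)$ as in \eqref{schur}. The outer determinants are
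\begin{gather*}
(xq)^{\binom N2+|\lambda|}V_Ns_\lambda\big(q^\delta\big)\qquad\text{and}\qquad(zq)^{\binom N2+|\mu|}V_Ns_\mu\big(q^\delta\big).
\end{gather*}
The middle one is $V(q^{n_1},\dots,q^{n_N})s_\mu(q^{\lambda+\delta})$. Finally, $V(q^{n_1},\dots,q^{n_N})=\det\big((q^{i-1})^{n_a}\big)=V_Ns_\lambda(q^\delta)$, again by \eqref{schur}.
\end{proof}

\begin{Corollary}\label{cor:small}
Suppose in addition that
\begin{gather}\label{smallxz}
\prod_{m=0}^\infty\big((1-|x||q|^m)(1-|z||q|^m)\big)^{-m-1}<2.
\end{gather}
Then $\Delta_N\ne0$ for every $N\ge1$, and $\log|\Delta_N|\le\frac12N^3\log|q|+O(N^2)$.
\end{Corollary}

\begin{proof}
Since Schur polynomials have nonnegative coefficients, both $|s_\mu(q^{\delta})|$ and $|s_\mu(q^{\lambda+\delta})|$ are at most $s_\mu(|q|^\delta)$. By Cauchy's identity, the sum of the absolute values of the terms of the series in \eqref{expansion} is therefore at most
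\begin{gather*}
\prod_{i,j=0}^{N-1}\big(1-|x||q|^{i+j}\big)^{-1}\big(1-|z||q|^{i+j}\big)^{-1}<2.
\end{gather*}
The term with $\lambda=\mu=\varnothing$ equals $1$. So the series is nonzero and has modulus less than $2$. The estimate now follows from \eqref{VN}, because $|(q;q)_l|$ is bounded.
\end{proof}

\subsection{The expansion at $q=\infty$}

We return to indeterminates $q$, $x$, $z$, $X$. The entries \eqref{fij} have degrees in $q$ that are linear in $i$ and $j$. The next result shows that there is cancellation of order $N^3$ in their determinant.

\begin{Theorem}\label{thm:infinity}
As a rational function of $q$, the determinant $\Delta_N$ has degree at most $-N^3/9$.
\end{Theorem}

\begin{proof}
Put $p=1/q$. We work in $\Q(x,z,X)((p))$ and write $\ord$ for the order in $p$, so the claim is that $\ord\Delta_N\ge N^3/9$. Note that $\ord\big(1/(1-xp^m)\big)\ge0$ for every $m\in\Z$. Hence the series
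\begin{gather*}
u_{ij}=-\sum_{k=1}^\infty\frac{z^{-k}p^{jk}}{1-xp^{k-i}},\qquad i\ge0,\quad j\ge1,
\end{gather*}
converge and have nonnegative order. They satisfy \eqref{rec}: the first relation follows by shifting $k$, and the second by summing a geometric series. Thus \eqref{unique} holds for $j\ge1$, with $Y=x(f_{01}-u_{01})$, and $\ord Y\ge0$.

With $\mathbf v(y)=(y,y^2,\dots,y^N)$, the $i$-th row of our matrix is therefore
\begin{gather*}
Yz^{-i}\,\mathbf v\big(p^i/x\big)-\sum_{k=1}^\infty\frac{z^{-k}}{1-xp^{k-i}}\,\mathbf v\big(p^k\big).
\end{gather*}
Expand the determinant by multilinearity. Let $I$ be the set of rows in which the first summand is chosen, and let $J=\{1,\dots,N\}\setminus I$. In a nonzero term the rows in $J$ use distinct values of $k$, which form a set $K$ with $|K|=|J|$. Collecting the terms with given $I$ and $K$, we write $\Delta_N$ as a convergent sum of products $ABC$. Here $\ord A\ge0$,
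\begin{gather*}
B=\det\left(\frac{p^i}{p^i-xp^k}\right)_{i\in J,\,k\in K},
\end{gather*}
and $C$ is the determinant with rows $\mathbf v(p^i/x)$, $i\in I$, and $\mathbf v(p^k)$, $k\in K$.

For an integer $l\ge1$, let $\alpha_l$, $\beta_l$, $\gamma_l$ be the numbers of elements $\ge l$ in $I$, $J$, $K$, respectively. Put
\begin{gather*}
a_l=\alpha_l+\gamma_l,\qquad b_l=\beta_l-\gamma_l,\qquad m_l=a_l+b_l=(N+1-l)_+.
\end{gather*}
For positive integers $i$ and $k$, the number $\min(i,k)$ counts the $l\ge1$ with $i\ge l$ and $k\ge l$. Now $C$ is, up to sign, the product of its $N$ nodes and their Vandermonde product. So
\begin{gather*}
\ord C\ge\sum_{l\ge1}\left(a_l+\binom{a_l}2\right)=\sum_{l\ge1}\frac{a_l(a_l+1)}2.
\end{gather*}
Since $x$ is an ind.\ variable, $\ord(p^i-xp^k)=\min(i,k)$ exactly, and \eqref{cauchy} gives
\begin{gather*}
\ord B=\sum_{l\ge1}\left(\beta_l+\binom{\beta_l}2+\binom{\gamma_l}2-\beta_l\gamma_l\right)=\sum_{l\ge1}\frac{b_l(b_l+1)}2.
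\end{gather*}
As $a_l+b_l\ge0$, it follows that
\begin{gather*}
\ord(ABC)\ge\sum_{l\ge1}\frac{a_l^2+b_l^2}2=\sum_{l\ge1}\frac{m_l^2}4+\sum_{l\ge1}\Big(a_l-\frac{m_l}2\Big)^2.
\end{gather*}
The first sum on the right is at least $N^3/12$. For the second, note that $a_1=N$ and $a_{l+1}\ge a_l-2$, because each integer occurs at most once in $I$ and at most once in $K$. Hence $a_{s+1}-m_{s+1}/2\ge(N-3s)/2$ for $0\le s\le N/3$, and the second sum is at least
\begin{gather*}
\int_0^{N/3}\frac{(N-3s)^2}4\,ds=\frac{N^3}{36}.
\end{gather*}
Since $\frac1{12}+\frac1{36}=\frac19$, the proof is complete.
\end{proof}

We clear denominators by setting
\begin{gather}\label{PN}
P_N(q,x,z,X)=(xz)^{N(N+1)/2}\,q^{1^2+2^2+\dots+N^2}\prod_{i=1}^N(x;q)_i(z;q)_i\cdot\Delta_N.
\end{gather}

\begin{Corollary}\label{cor:poly}
We have $P_N\in\Z[q,x,z,X]$. Its degrees in $x$, $z$ and $X$ are $O(N^2)$, and
\begin{gather*}
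\log\|P_N\|=O(N^2),\qquad\deg_qP_N\le\tfrac59N^3+O(N^2).
\end{gather*}
If $q$, $x$, $z$, $X$ are numbers as in Corollary~$\ref{cor:small}$, then
\begin{gather}\label{Psmall}
P_N(q,x,z,X)\ne0,\qquad\log|P_N(q,x,z,X)|\le\tfrac56N^3\log|q|+O(N^2).
\end{gather}
\end{Corollary}

\begin{proof}
By \eqref{fij}, $x^jz^iq^{ij}(x;q)_i(z;q)_jf_{ij}$ is a polynomial with integer coefficients. Its degrees in $x$ and $z$ are at most $i+j$, it is linear in $X$, and its norm is at most $(i+1)(j+1)2^{i+j}$. Moreover $\sum_ii\sigma(i)\le\sum_ii^2$ for every permutation $\sigma$. Expanding the determinant gives all assertions about the polynomial except the one on $\deg_q$. For that one, Theorem~\ref{thm:infinity} yields the coefficient $\frac13+\frac16+\frac16-\frac19=\frac59$. Finally, \eqref{Psmall} follows from Corollary~\ref{cor:small}, as $\frac13+\frac12=\frac56$.
\end{proof}

\begin{Remark}
The quotient of the exponents $\frac56$ and $\frac59$ is $\frac32$. As we shall see, a quotient greater than $1$ proves irrationality, while non-quadraticity requires a quotient greater than $2$. The missing amount comes from cyclotomic factors of $P_N$, which appear when $z$ is a power of $q$.
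\end{Remark}

\section{Expansions at roots of unity}\label{sec:roots}

Fix an integer $c\ge1$. Implied constants may depend on $c$. Let $\mathcal O_d$ be the localization of $\Q[q]$ at $\Phi_d$, and let $\ord_d$ be its valuation. For a polynomial or Laurent series with coefficients in $\Q(q)$, we let $\ord_d$ denote the infimum of the valuations of the coefficients. Recall that $\ord_d(1-q^m)$, for $m\ge1$, is $1$ if $d\mid m$ and $0$ otherwise. For $\nu=1,2$ define
\begin{gather*}
e_d^{(\nu)}=\begin{cases}\displaystyle\sum_{i=0}^{N-1}\Big\lfloor\frac i{\nu d}\Big\rfloor-N,&d\le N/2,\\[3mm]
-\nu\,(N+c-d)_+,&d>N/2.\end{cases}
\end{gather*}

\begin{Lemma}\label{lem:cyc1}
Let $z=q^c$, and expand $\Delta_N$ in $\Q(q)[X]((x))$. Then $\ord_d\Delta_N\ge e_d^{(1)}$ for all $d\ge1$.
\end{Lemma}

\begin{proof}
In \eqref{fij}, only the terms $x^n/(1-q^{c+n})$ with $n<j$ can have a pole at $\Phi_d$, and such a pole is simple. It can occur only if $c+j-1\ge d$, hence in at most $(N+c-d)_+$ columns. This settles the case $d>N/2$.

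For $d\le N/2$ we use the formal power series
\begin{gather*}
u_{ij}=\sum_{n=0}^\infty\frac{x^nq^{in}}{1-q^{c+j+n}},\qquad i,j\ge0,
\end{gather*}
which satisfy \eqref{rec} with $z=q^c$. By \eqref{unique}, with $Y=X-u_{00}$, we have $\Phi_df_{ij}=g_j(q^i)$, where
\begin{gather*}
g_j(y)=\sum_{n=0}^\infty\frac{\Phi_d}{1-q^{c+j+n}}\,x^ny^n+\Phi_d\cdot(X-u_{00})\,x^{-j}y^{-c-j}.
\end{gather*}
This is a Laurent series in $x$ with coefficients in $\mathcal O_d[X][y,y^{-1}]$. By Lemma~\ref{lem:taylor}, $\Phi_d^N\Delta_N$ is divisible by $V(q,q^2,\dots,q^N)$ in $\mathcal O_d[X]((x))$. The valuation of this Vandermonde product is the number of pairs $1\le i<l\le N$ with $d\mid l-i$, which is $\sum_{i=0}^{N-1}\lfloor i/d\rfloor$.
\end{proof}

If $x$ is a power of $q$ as well, both single sums in \eqref{fij} have poles. A weaker divisibility survives.

\begin{Lemma}\label{lem:cyc2}
Let $x=z=q^c$. Then $\ord_d\Delta_N\ge e_d^{(2)}$ for all $d\ge1$.
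\end{Lemma}

\begin{proof}
Multiply by $\Phi_d$ the rows with $c+i-1\ge d$ and the columns with $c+j-1\ge d$. By \eqref{fij}, all entries then lie in $\mathcal O_d[X]$. This settles the case $d>N/2$.

For $d\le N/2$ we iterate the second relation in \eqref{rec} to get
\begin{gather*}
\Phi_df_{ij}=(\Phi_df_{i0})\,g_j(q^i)+\tilde g_j(q^i),\\
g_j(y)=(q^cy)^{-j},\qquad\tilde g_j(y)=-\sum_{n=0}^{j-1}\frac{\Phi_d}{1-q^{c+n}}(q^cy)^{n-j}.
\end{gather*}
Here $\Phi_df_{i0}\in\mathcal O_d[X]$ and $g_j,\tilde g_j\in\mathcal O_d[y,y^{-1}]$. By multilinearity, $\Phi_d^N\Delta_N$ is an $\mathcal O_d[X]$-linear combination of determinants with rows $(g_j(q^i))_j$ for $i$ in a set $I$, and rows $(\tilde g_j(q^i))_j$ for $i$ in its complement $J$. We apply Lemma~\ref{lem:taylor} to each of the two groups of rows. It shows that such a determinant is divisible by $V((q^i)_{i\in I})V((q^i)_{i\in J})$.

Consider a residue class modulo $d$ which has $m'$ elements in $I$ and $m''$ elements in $J$. Its contribution to the valuation of this product is
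\begin{gather*}
\binom{m'}2+\binom{m''}2\ge\sum_{r=0}^{m'+m''-1}\Big\lfloor\frac r2\Big\rfloor,
\end{gather*}
since the left-hand side is a sum of $m'+m''$ members of the list $0,0,1,1,2,2,\dots$. Summation over the residue classes gives $\sum_{i=0}^{N-1}\lfloor i/(2d)\rfloor$.
\end{proof}

We now remove these factors from $P_N$. Let
\begin{gather*}
\Omega^{(\nu)}(q)=\prod_{i=1}^N(q^c;q)_i^\nu\prod_{d\le N+c}\Phi_d(q)^{e_d^{(\nu)}},\\
P_N^{(1)}=\frac{P_N(q,x,q^c,X)}{\Omega^{(1)}(q)},\qquad P_N^{(2)}=\frac{P_N(q,q^c,q^c,X)}{\Omega^{(2)}(q)},
\end{gather*}
and put
\begin{gather*}
\kappa_1=\frac29+\frac7{4\pi^2},\qquad\kappa_2=\frac{13}{72}+\frac7{4\pi^2}.
\end{gather*}

\begin{Theorem}\label{thm:reduced}
For $\nu=1,2$, the quotient $P_N^{(\nu)}$ is a polynomial with integer coefficients. Its degrees in $x$ and $X$ are $O(N^2)$, and
\begin{gather*}
\log\big\|P_N^{(\nu)}\big\|=O\big(N^2\log^3N\big),\qquad\deg_qP_N^{(\nu)}\le\kappa_\nu N^3+O\big(N^2\log N\big).
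\end{gather*}
Moreover, for complex $q$ with $|q|<1$, uniformly in $q$,
\begin{gather}\label{omega}
\big|\log|\Omega^{(\nu)}(q)|\big|=O\Big(N^2\log^2N\cdot\log\frac2{1-|q|}\Big).
\end{gather}
\end{Theorem}

\begin{proof}
We have $\Omega^{(\nu)}=\pm\prod_{d\le N+c}\Phi_d^{\omega_d}$ with integers $\omega_d=O(N^2/d)$. By \eqref{PN} and Lemmas~\ref{lem:cyc1} and~\ref{lem:cyc2}, the numerator of $P_N^{(\nu)}$ has $\ord_d\ge\omega_d$ for each $d$. This numerator has integer coefficients and the $\Phi_d$ are monic, so $P_N^{(\nu)}$ is a polynomial with integer coefficients. Its degrees in $x$ and $X$ are those of the numerator. The estimate \eqref{omega} follows from \eqref{phibound} and $\sum_{d\le u}\tau(d)/d=O(\log^2u)$.

Next we find the degree of $\Omega^{(\nu)}$. For $N/2<d\le N$, the sum $\sum_{i<N}\lfloor i/(\nu d)\rfloor$ is $N-d$ if $\nu=1$ and $0$ if $\nu=2$. Hence, for all $d\le N+c$,
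\begin{gather*}
e_d^{(\nu)}=\sum_{i=0}^{N-1}\Big\lfloor\frac i{\nu d}\Big\rfloor-2(N-d)_++2\Big(\frac N2-d\Big)_++O(1).
\end{gather*}
By \eqref{phisums},
\begin{gather*}
\deg\Omega^{(\nu)}=\left(\frac\nu6+\frac1{6\nu^2}-\frac7{4\pi^2}\right)N^3+O\big(N^2\log N\big).
\end{gather*}
By Corollary~\ref{cor:poly}, substituting $q^c$ for $z$ or $x$ raises the degree of $P_N$ in $q$ by at most $O(N^2)$. Since $\frac59-\frac13=\frac29$ and $\frac59-\frac38=\frac{13}{72}$, the bound for $\deg_qP_N^{(\nu)}$ follows.

It remains to bound the coefficients. On the torus $|q|=1-1/N$, $|x|=|X|=1$, Corollary~\ref{cor:poly} and \eqref{omega} give $\log|P_N^{(\nu)}|\le O(N^2\log^3N)$. By Cauchy's inequalities, each coefficient is at most the maximum on this torus multiplied by $(1-1/N)^{-O(N^3)}=e^{O(N^2)}$. The number of coefficients is bounded by a power of $N$.
\end{proof}

We combine Corollary~\ref{cor:poly} and Theorem~\ref{thm:reduced} with Liouville's inequality to obtain our main result.

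\begin{Theorem}\label{thm:main}
Let $q$, $x$, $z$ be nonzero complex algebraic numbers with $|q|<1$, $|z|<1$ and $xq^m\ne1$ for all $m\ge0$. Suppose that $F(x,z)$ is algebraic, and let $D=[\Q(q,x,z,F(x,z)):\Q]$. Then
\begin{gather*}
D\,\hh(q)\ge\rho\,\log\frac1{|q|},
\end{gather*}
where one may take
\begin{alignat*}{2}
&\rho=\rho_0=\frac32&&\text{in all cases},\\
&\rho=\rho_1=\frac{30\pi^2}{8\pi^2+63}=2.0857\dots&&\text{if }z=q,\\
&\rho=\rho_2=\frac{60\pi^2}{13\pi^2+126}=2.3286\dots\qquad&&\text{if }x=z=q.
\end{alignat*}
\end{Theorem}

\begin{proof}
Choose $c$ so large that $x'=xq^{c-1}$ and $z'=zq^{c-1}$ have modulus less than $1$ and satisfy \eqref{smallxz}. By \eqref{feq}, the number $X=F(x',z')$ lies in the same field of degree $D$. In the second case $z'=q^c$, and in the third case $x'=z'=q^c$.

Put $P_N^{(0)}=P_N$ and $\kappa_0=\frac59$. Let $\nu=0,1,2$ according to the case, and let $\xi_N$ be the value of $P_N^{(\nu)}$ at $q$, $x'$, $z'$, $X$. By \eqref{Psmall} and \eqref{omega},
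\begin{gather*}
\xi_N\neq0,\qquad\log|\xi_N|\le-\tfrac56N^3\log\frac1{|q|}+o(N^3).
\end{gather*}
On the other hand, Theorem~\ref{thm:liouville}, together with Corollary~\ref{cor:poly} or Theorem~\ref{thm:reduced}, gives
\begin{gather*}
\log|\xi_N|\ge-D\kappa_\nu\hh(q)N^3-o(N^3).
\end{gather*}
Let $N\to\infty$ and note that $\rho_\nu=5/(6\kappa_\nu)$.
\end{proof}

\begin{Corollary}\label{cor:main}
Let $t$ be a real algebraic integer with $|t|>1$ whose other conjugates, if any, have modulus at most $1$. Let $r\in\Q(t)$, with $r\ne0$ and $r\ne-t^n$ for all $n\ge1$. Then
\begin{gather*}
\sum_{n=1}^\infty\frac1{t^n+r}
\end{gather*}
is not algebraic of degree $1$ or $2$ over $\Q(t)$.
\end{Corollary}

\begin{proof}
We take $q=1/t$, $x=-rq$ and $z=q$ in Theorem~\ref{thm:main}, see \eqref{spec}. The assumption on $t$ gives $[\Q(t):\Q]\,\hh(q)=\log|t|$. If the sum had degree at most $2$ over $\Q(t)$, we would get $D\,\hh(q)\le2\log(1/|q|)$. This contradicts $\rho_1>2$.
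\end{proof}

\begin{Example}
For $t=2$ and $r=-1,1,-3$ we find that none of the numbers
\begin{gather*}
E=\sum_{n=1}^\infty\frac1{2^n-1},\qquad\sum_{n=1}^\infty\frac1{2^n+1},\qquad\sum_{n=1}^\infty\frac1{2^n-3}
\end{gather*}
is a quadratic irrational. In particular, the continued fraction of $E$ is not eventually periodic, and $1$, $E$, $E^2$ are linearly independent over $\Q$.
\end{Example}

The symmetry of $F$ turns this into a statement on Lucas sequences.

\begin{Corollary}\label{cor:lucas}
Let $\alpha$ be a unit of a real quadratic field with $|\alpha|>1$, let $\beta$ be its conjugate, and put $U_n=(\alpha^n-\beta^n)/(\alpha-\beta)$. If $w\in\Q(\alpha)$ and $0<|w|<|\alpha|$, then $\sum_{n\ge1}w^n/U_n$ is not algebraic of degree $1$ or $2$ over $\Q(\alpha)$.

In particular, $\psi=\sum_{n\ge1}1/F_n$ is not a quadratic irrational, and it lies in no quadratic extension of $\Q(\sqrt5)$.
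\end{Corollary}

\begin{proof}
With $q=\beta/\alpha=\pm\alpha^{-2}$ and $x=w/\alpha$, the sum equals
\begin{gather*}
(\alpha-\beta)\,xF(q,x)=(\alpha-\beta)\,xF(x,q).
\end{gather*}
Here $\hh(q)=\log|\alpha|=\frac12\log(1/|q|)$, so Theorem~\ref{thm:main} forces $D\ge2\rho_1>4$ if the sum is algebraic. The Fibonacci case is $\alpha=(1+\sqrt5)/2$, $w=1$.
\end{proof}

Our last application is to rational bases.

\begin{Corollary}\label{cor:chowla}
Let $a>b\ge1$ be coprime integers and let $t=a/b$. Then $\sum_{n\ge1}1/(t^n-1)$ is irrational if
\begin{gather*}
\frac{\log b}{\log a}<1-\frac1{\rho_2}=\frac{47\pi^2-126}{60\pi^2}=0.5705\dots.
\end{gather*}
If $\log b/\log a<1-1/\rho_1=0.5205\dots$, then $\sum_{n\ge1}1/(a^n-b^n)$ is irrational, and so is $\sum_{n\ge1}1/(t^n+r)$ for every rational $r\ne0$ for which it is defined.
\end{Corollary}

\begin{proof}
We take $q=b/a$ in Theorem~\ref{thm:main}, so that $\hh(q)=\log a$. The three sums are $qF(q,q)$, $a^{-1}F(1/a,q)$ and $qF(-rq,q)$. If one of them is rational, then $D=1$, and $\log a\ge\rho(\log a-\log b)$ with $\rho=\rho_2$ for the first sum and $\rho=\rho_1$ for the other two.
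\end{proof}

\begin{Remark}
The range of \cite{BV} for Chowla's conjecture corresponds to $\rho=\big(\frac12+\frac1{\pi^2}\big)^{-1}=1.66\dots$, which is below the threshold $2$ for non-quadraticity. To include the base $3/2$ one would need $\rho>\log3/\log(3/2)=2.709\dots$, and to show that $E$ is not cubic one would need $\rho>3$. Our estimates give neither.
\end{Remark}

\end{document}
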